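\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
\large
\underline{Generic nonexistence of many-frequency localized}\\
\underline{excitations in nonlinear discrete systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1cm}

\noindent ABSTRACT\\
Many-frequency localized excitations of a Hamiltonian lattice have long been
expected to be destroyed by resonances with the phonon band. We prove this for
one-dimensional lattices with a single-well ground state and a phonon gap. For
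almost every smooth nearest neighbour potential $U(X_{l-1},X_l)$, in the sense
of prevalence, every exponentially localized quasiperiodic solution on a $C^n$
torus of dimension $n$ is periodic in time. There is no restriction on the
amplitude, the coupling strength, the number of frequencies or their
arithmetic. If the interaction is fixed and only the on-site potential is
varied, we exclude all such solutions whose maximal amplitude is modulated. The
nonlinear terms in the tails are kept throughout. The proof combines a
radiation estimate at complex frequencies with a count of localized
trajectories.

\medskip\noindent PACS number(s): 45.05.+x ; 63.20.Pw ; 63.20.Ry

\section{Introduction}

Translationally invariant nonlinear lattices support nonlinear localized
excitations (NLEs), also called discrete breathers. The existence of
time-periodic NLEs was proved by MacKay and Aubry \cite{ma}; see
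\cite{aubry,fg} for reviews. Flach \cite{flach} argued that NLEs with two or
more independent frequencies cannot exist if the lattice has a phonon band. He
linearized the map for the Fourier components in the tails of the excitation.
Infinitely many combination frequencies lie in the band, and for each of them
the linear map has no decaying solution.

This argument does not prove nonexistence. A resonant component may vanish, or
it may be driven by the nonlinear terms in the tail and decay with them. The
resonances give infinitely many conditions, and one has to show that these
cannot all be fulfilled by a solution about which nothing is known in advance.

Quasiperiodic or almost periodic NLEs have been constructed for lattices without
linear dispersion \cite{yuan}, with disorder \cite{fsw}, and with an additional
symmetry \cite{ja,bv}. Qin and Li \cite{ql} have recently announced a smooth
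convex on-site potential for which the homogeneous Klein-Gordon chain has
exponentially localized tori of every finite dimension. We have seen only the
announcement and do not use it. It would imply that nonexistence fails for some
potentials.

The closest rigorous results on the negative side are of two kinds. The first
kind is local. Sigal \cite{sigal} and Soffer and Weinstein \cite{sw} treat
perturbations of linear bound states of wave equations, and Bambusi
\cite{bambusi} proves asymptotic stability of certain breathers at weak
coupling. The second kind assumes an exactly linear medium outside the nonlinear
region \cite{kk,as}. We know of no theorem which excludes many-frequency NLEs of
arbitrary amplitude in a generic homogeneous anharmonic chain. Whether invariant
tori exist in the presence of a continuous band is Problem 3 in Yuan's list
\cite{yuan2}, where a negative answer is expected in general.

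In this paper we prove such a theorem. The mechanism is as follows. In a
modulated oscillation a particle keeps turning at new positions. A tiny bump of
the potential at such a position is hardly felt until the particle turns on it,
and then it gives a kick. We show that for a given past at most one height of
the bump, from a large finite list, is compatible with localization. There are
too few localized trajectories to match all the bumps of a typical potential.
The general scheme of counting pseudo-orbits and applying the Borel-Cantelli
lemma is known from the work of Kaloshin and Hunt \cite{kh} on periodic points
of finite-dimensional maps.

\section{Formulation of the problem}

We consider the Hamiltonian
\begin{equation}
H=\sum_{l\in\Z}\Big(\frac12P_l^2+U(X_{l-1},X_l)\Big)
\end{equation}
with the equations of motion
\begin{equation}
\ddot X_l=-\partial_2U(X_{l-1},X_l)-\partial_1U(X_l,X_{l+1}). \label{eom}
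\end{equation}
The displacements lie in a compact interval $J$, arbitrarily large, with $0$ in
its interior. The potentials form the space of all $U\in C^\infty(J^2)$ with
$\nabla U(0,0)=0$. Put $V(u)=U(u,u)$. We call $U$ {\sl admissible} if
\begin{equation}
\partial_1\partial_2U<0\ \mbox{ on }J^2,\qquad V''(0)>0,\qquad
uV'(u)>0\ \mbox{ for }u\in J\setminus\{0\}. \label{adm}
\end{equation}
These conditions define an open set. The models of \cite{flach} have the form
\begin{equation}
U(u,v)=V(v)+\Phi(v-u),\qquad \Phi(0)=\Phi'(0)=0, \label{kg}
\end{equation}
and for them the first condition reads $\Phi''>0$. With $v_2=V''(0)$ and
$\phi_2=-\partial_1\partial_2U(0,0)$ the linearized equation is
$\ddot X+\cL_0X=0$, where
\[
(\cL_0X)_l=(v_2+2\phi_2)X_l-\phi_2(X_{l-1}+X_{l+1}).
\]
The band edges are given by $\omega_-^2=v_2$ and $\omega_+^2=v_2+4\phi_2$.
Sequences are measured in $\ell^2$. For states $Z=(X,P)$ we use the equivalent
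norm $\|Z\|^2=\|P\|^2+\langle X,\cL_0X\rangle$, which the linear flow conserves.

By an NLE we mean a solution with values in $J$ such that
$|X_l(t)|\le Ce^{-c|l|}$ for all $l$ and $t\in\R$, with some $C,c>0$. By
(\ref{eom}) the accelerations, and hence the momenta, obey a similar bound. The
NLE is {\sl quasiperiodic} if for some $n\ge2$
\begin{equation}
X_l(t)=K_l(\omega t),\qquad K_l\in C^n(\T^n),\quad \T^n=\R^n/\Z^n, \label{qp}
\end{equation}
where $\omega\in\R^n$ has rationally independent components. By continuity
$K_l(\theta+\omega t)$ is then an NLE for every $\theta$.

We say that a property holds for {\sl almost every} potential if there is a
compactly supported probability measure on the space of potentials such that,
for every $U_0$, the property holds for $U_0+W$ for almost all $W$. This is
the usual substitute for full Lebesgue measure in infinite dimensions
\cite{chr,hsy}. Our measure can be supported in any neighbourhood of zero, so
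the potentials concerned are also dense.

\begin{theorem}
For almost every $U$ the following holds. If $U$ is admissible, then every
quasiperiodic NLE is periodic in time.
\end{theorem}

\begin{theorem}
Fix any smooth $\Phi$ with $\Phi''>0$ in (\ref{kg}). For almost every
$V\in C^\infty(J)$ with $V'(0)=0$ the following holds if $U$ is admissible. Let
a quasiperiodic NLE have $M=\max_{l,\theta}K_l(\theta)>0$. Then there is $h<M$
such that every turning point above $h$, of any particle, lies exactly at $M$.
The value $M$ is attained on a compact hypersurface of $\T^n$, which every orbit
crosses with bounded gaps in time. The analogous statement holds for a negative
minimum.
\end{theorem}

Thus a generic on-site potential alone forbids any beating of the maximal
amplitude. For example, it excludes every torus on which $M$ is attained only at
isolated points.

Let us construct the measure. We use a countable family of observables $y(u,v)$
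which vanish at the origin. For Theorem 2 these are $y=\pm v$. For Theorem 1 we
add
\begin{equation}
y=v-p(u-a)^2+pa^2,\qquad y=u-p(v-a)^2+pa^2,\qquad
p\in\mathbb N,\ a\in\mathbb Q. \label{obs}
\end{equation}
For positive integers $j$ and $T$ put
\begin{equation}
\epsilon=e^{-T^{1/5}},\qquad \rho=\rho_j=e^{-4^jT^{1/10}},\qquad
Q=\lceil e^{\ln^3T}\rceil .
\end{equation}
Fix $\chi\in C_c^\infty((-2,2))$ with $\chi'\ge0$ on $(-\infty,1]$ and $\chi'=1$
on $[-1,1]$. A {\sl block} of bumps is
\begin{equation}
W_{y,j,T}=\epsilon\rho\sum_{i\in\Z:\ 1/T\le i\rho\le T}\xi_i\,\chi(y/\rho-i).
\label{block}
\end{equation}
The coefficients $\xi_i$ of all blocks are independent and uniformly distributed
on $\{1/Q,2/Q,\dots,1\}$.

The $C^r$ norm of a block is at most $C_{y,r}\,\epsilon\rho^{1-r}$, which is
summable in $T$ for fixed $y,j,r$. We enumerate the pairs $(y,j)$. For the
$\nu$-th pair we keep only $T\ge T_\nu$, with $T_\nu$ so large that $4\rho<1/T$
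and the bounds on the $C^\nu$ norms sum to less than $2^{-\nu}$. Let $W$ be the
sum of all these blocks. It ranges over a compact subset of $C^\infty$, which
shrinks to zero as the $T_\nu$ increase. All derivatives of $W$ vanish at the
origin, so $U=U_0+W$ has the same $v_2$ and $\phi_2$ as $U_0$. We may assume
that both are positive.

Along a solution write $y_l(t)=y(X_{l-1}(t),X_l(t))$. We call a level $h_0>0$
{\sl regular}, with constant $\eta>0$, if for all $l$ and $t$
\begin{equation}
y_l\ge h_0,\quad|\dot y_l|\le\eta\quad\Longrightarrow\quad
\ddot y_l\le-\eta. \label{reg}
\end{equation}
A {\sl peak} is a pair $(l,t)$ with $\dot y_l(t)=0$ and $y_l(t)>h_0$. Its height
is $y_l(t)$. For given $y,h_0,\eta$ let $E_T$ be the event that
$\partial_1\partial_2U\le-\eta$ on $J^2$ and that some NLE has the following
properties:
\begin{itemize}
\item[(i)] it stays in
$\cK=\{Z:\ |X_l|,|P_l|\le\eta^{-1}e^{-\eta|l|}\mbox{ for all }l\}$;
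\item[(ii)] it satisfies (\ref{reg});
\item[(iii)] during $[0,T]$ it has at least $\eta T$ peaks with heights at least
$h_0+\eta$ which differ pairwise by more than $T^{-3}$.
\end{itemize}
Such events are projections of Borel subsets of Polish spaces, and so are
universally measurable.

\begin{proposition}
With probability one, for every $y$ in the family and all rational $h_0,\eta>0$,
only finitely many of the events $E_T$ occur.
\end{proposition}

We prove the proposition in Sections 3 and 4 and deduce the theorems in
Section 5. From now on $T$ is large. The constants $c,C>0$ may depend on
$U_0,y,h_0,\eta$, but not on $T$ or on the random coefficients.

\section{Radiation in the tails}

The difference of two NLEs solves a forced linear equation
\begin{equation}
\ddot w+\cL(t)w=F,\qquad (\cL w)_l=d_lw_l-b_lw_{l-1}-b_{l+1}w_{l+1},
\label{lin}
\end{equation}
whose continuous coefficients obey
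\begin{equation}
b_l(t)\ge\eta,\qquad |b_l(t)-\phi_2|+|d_l(t)-v_2-2\phi_2|\le Ce^{-\eta|l|}.
\label{coef}
\end{equation}
Put $\cB=\cL-\cL_0$. For ${\rm Re}\,\sigma>0$ let $\lambda(\sigma)$ be the root
with $|\lambda|>1$ of
\begin{equation}
\phi_2(\lambda+\lambda^{-1})=\sigma^2+v_2+2\phi_2. \label{disp}
\end{equation}
This is the eigenvalue of the linearized map of \cite{flach} at the complex
frequency $i\sigma$. It is analytic in $\sigma$ and extends continuously to the
band $i[\omega_-,\omega_+]$, where $|\lambda|=1$. On a time interval $[0,T']$
with $T'\le T$ we define
\[
s=\ln^4T,\qquad \delta=e^{-T^{1/20}},\qquad
[F]=\sum_l\int_0^{T'}\lambda(s)^le^{-st}|F_l(t)|\,dt .
\]
The next statement says that a chain which is kicked from rest cannot return to
rest.

\begin{lemma}
Fix $L_0$. For large $T$ no solution of (\ref{lin}), (\ref{coef}) on $[0,T']$
has all of the following properties:
\begin{itemize}
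\item[(a)] $\|(w,\dot w)\|\le T^3$ at all times, and $\|(w,\dot w)\|\le\delta$
at $t=0$ and $t=T'$;
\item[(b)] $F=F^0+F^1$, both parts vanish for $|l|>L_0$, and
$\int\|F\|\,dt\le T^3$;
\item[(c)] $F^0\ge0$, $[F^0]\ge e^{-3s}$ and $[F^1]\le[F^0]/s$.
\end{itemize}
\end{lemma}

\noindent{\sl Proof.} Suppose that $w$ exists. Let us first remove its initial
data. Put $L=\lceil2\eta^{-1}\ln T\rceil$. Let $\bar w$ solve the homogeneous
equation with the operator $\cL_0+1_{|l|>L}\cB$ and the initial data of $w$.
Since $\|1_{|l|>L}\cB\|\le CT^{-2}$, the norm of its state stays below
$C\delta$. Then $q=w-\bar w$ has zero initial data, its final state has norm at
most $C\delta$, and
\[
\ddot q+\cL q=\tilde F,\qquad \tilde F=F-1_{|l|\le L}\cB\bar w .
\]
The force is confined to $|l|\le L$. By Gronwall's inequality in weighted
spaces, $q$ decays in $l$ faster than every exponential.

We define the radiation amplitude
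\begin{equation}
R(\sigma)=\int_0^{T'}e^{-\sigma t}\sum_l\lambda^l(\tilde F-\cB q)_l\,dt
=e^{-\sigma T'}\sum_l\lambda^l(\dot q_l+\sigma q_l)(T'). \label{R}
\end{equation}
The two expressions agree because $\tilde F-\cB q=\ddot q+\cL_0q$ and
$\sum\lambda^l(\cL_0q)_l=-\sigma^2\sum\lambda^lq_l$. We will obtain
contradictory bounds on $R(s)$.

\medskip\noindent{\sl 1. The amplitude on the band.} Here $|\lambda|=1$. In the
second form of (\ref{R}) the sites $|l|\le T^2$ contribute at most $CT\delta$.
The others contribute at most $e^{CT-T^2}$, by Gronwall's inequality with the
weight $e^{|l|}$. Hence
\begin{equation}
|R|\le CT\delta\quad\mbox{on }i[\omega_-,\omega_+]. \label{band}
\end{equation}

\medskip\noindent{\sl 2. Continuation to the real axis.} Put
$g(\sigma)=\ln|\lambda(\sigma)|$ and $\alpha={\rm Re}\,\sigma$. From
(\ref{disp}) we find
\[
4\phi_2\cosh g=\sum_\pm|\sigma^2+\omega_\pm^2|
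=\sum_\pm\sqrt{(|\sigma|^2-\omega_\pm^2)^2+4\alpha^2\omega_\pm^2}\;.
\]
The right side is the sum of the distances from the point $(|\sigma|^2,0)$ to
the points $(\omega_\pm^2,\pm2\alpha\omega_\pm)$. It is convex in $|\sigma|^2$
and smallest at $|\sigma|=\omega_0:=\sqrt{\omega_-\omega_+}$. So the minimum
$g_*(\alpha)$ of $g$ on the line ${\rm Re}\,\sigma=\alpha$ is attained on a
curve $\Gamma$, which consists of the quarter circle from $i\omega_0$ to
$\omega_0$ and the ray $[\omega_0,\infty)$. Explicitly,
\[
4\phi_2\cosh g_*(\alpha)=
\begin{cases}
\sqrt{16\phi_2^2+4\alpha^2(\omega_-+\omega_+)^2}\,,&\alpha\le\omega_0,\\
2\alpha^2+\omega_-^2+\omega_+^2\,,&\alpha\ge\omega_0 .
\end{cases}
\]
Thus $g_*$ increases continuously from $0$ to $\infty$. Let $\gamma$ be its
inverse.

Conjugated with the weight $e^{\mu l}$, the propagator
$\cL_0^{-1/2}\sin(t\cL_0^{1/2})$ is the Fourier multiplier
$\sinh(\sigma t)/\sigma$ on the circle $|\lambda|=e^\mu$. Its norm is therefore
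at most $te^{\gamma(\mu)t}$. Put
\[
S(\mu)=\sup_te^{-\gamma(\mu)t}\|e^{\mu l}q(t)\|,\qquad\mu'=\max(\mu-\eta,0).
\]
Duhamel's formula and (\ref{coef}) give
\[
S(0)\le CT^3,\qquad S(\mu)\le CT^4e^{\mu L}+CT^2e^{\mu}S(\mu').
\]
For $\mu\le3\ln s$ we iterate $O(\ln s)$ times and obtain
$S(\mu)\le e^{C\ln T\ln s}$.

Consider the open set
$D=\{\sigma:\ \alpha>0,\ g(\sigma)<g_*(\alpha)+\eta/2\}$. For $\sigma\in D$ and
$\mu=g_*(\alpha)$ we have
$|\lambda|^le^{-\eta|l|}\le e^{\mu l}e^{-\eta|l|/2}$, and hence
$|\sum\lambda^l(\cB q)_l|\le C|\lambda|S(\mu)e^{\alpha t}$. The first form of
(\ref{R}) now yields
\begin{equation}
|R(\sigma)|\le e^{\ln^2T}\quad\mbox{for }\sigma\in D,\ |\sigma|\le2s.
\label{apriori}
\end{equation}

The set $D$ does not depend on $T$. It contains a half disc centred at
$i\omega_0$ and the rest of $\Gamma$. Since
$|\lambda|\sim|\sigma|^2/\phi_2$ at infinity, it also contains the discs
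$|\sigma-\alpha|<c\alpha$ for all large real $\alpha$. We apply the
two-constants theorem to (\ref{band}) and (\ref{apriori}) in the half disc. We
then apply the three-circles theorem along a chain of $O(\ln s)$ discs which
follows $\Gamma$ to the point $s$. Each disc reduces the exponent of smallness
by at most a fixed factor. Thus, with some $\vartheta\ge s^{-C}$,
\begin{equation}
|R(s)|\le e^{\ln^2T}(CT\delta)^{\vartheta}\le e^{-T^{1/30}}. \label{upper}
\end{equation}

\medskip\noindent{\sl 3. Lower bound.} Now $\lambda=\lambda(s)$ is positive and
$\phi_2\lambda=s^2+O(1)$. Put
\[
\psi_l=s^2\lambda^le^{-st}q_l,\qquad f_l=\lambda^le^{-st}\tilde F_l,\qquad
\beta_l=b_l/\phi_2,\qquad k(t)=s^2te^{-st}.
\]
The kernel $k$ is positive with integral one, and convolution with it inverts
$s^{-2}(\partial_t+s)^2$. The equation for $q$ and the first form of (\ref{R})
become
\begin{align}
\psi_l&=k*(\beta_l\psi_{l-1}+f_l+e_l),\qquad
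|e_l|\le Cs^{-2}(|\psi_{l-1}|+|\psi_l|+|\psi_{l+1}|),\label{rec}\\
R(s)&=\sum_l\int\big(f_l+(\beta_l-1)\psi_{l-1}\big)dt
+O\Big(s^{-2}\sum_le^{-\eta|l|}\|\psi_l\|_{L^1}\Big).\label{Rs}
\end{align}

For $t>T'$ set $\beta_l=1$ and $f_l=0$. Let $\cP f$ be the solution of
(\ref{rec}) with $e=0$ which vanishes for $l\to-\infty$. By (\ref{coef}),
$\prod_l\max(1,\sup\beta_l)\le C$ and $\prod_l\min(1,\inf\beta_l)\ge c$. Hence
$\|(\cP f)_l\|_{L^1}\le C\sum_{m\le l}\|f_m\|_{L^1}$, and $\cP$ is bounded in
the norm $\|f\|_*=\sum_le^{-\eta l/2}\|f_l\|_{L^1}$. On $[0,T']$ we have
$\psi=\cP(f+e)$. For large $s$ this gives
$\|\psi-\cP f\|_*\le Cs^{-2}\|f\|_*$ on that interval.

We may therefore replace $\psi$ by $\cP f$ in (\ref{Rs}). With
$I_l=\int_0^\infty(\cP f)_l\,dt$, the $l$-th term of the sum is then
$I_l-I_{l-1}$. Consequently
\[
R(s)=\Lambda(f)+O(s^{-2}\|f\|_*),\qquad\Lambda(f)=\lim_{l\to\infty}I_l .
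\]
The functional $\Lambda$ is linear and
$|\Lambda(f)|\le C\sum\|f_l\|_{L^1}$. For $f\ge0$ we have
$I_l\ge(\inf\beta_l)I_{l-1}+\int f_l$, so that
$\Lambda(f)\ge c\sum\|f_l\|_{L^1}$. The part of $f$ which comes from
$\tilde F-F$ is at most $\delta^{1/2}$ in both norms. By (b) and (c),
\[
R(s)\ge(c-C/s)[F^0]-C\delta^{1/2}\ge\tfrac c2\,e^{-3\ln^4T}.
\]
This contradicts (\ref{upper}). \done

\section{Counting of localized trajectories}

Consider all potentials obtained from $U_0+W$ by deleting some bumps. We extend
them to $\R^2$ by a fixed linear extension operator with uniform $C^3$ bounds.
Let $\Psi$ denote the time-one map of any of them. We first show that localized
trajectories can be described by short words.

\begin{lemma}
Let $e^{-T^{1/4}}\le\Delta\le1$. There is a set of at most $e^{CT\ln^2T}$ words
$(a_0,\dots,a_T)$ with the following property. To any maps
$\Psi_0,\dots,\Psi_{T-1}$ and any $Z_0,\dots,Z_T\in\cK$ with
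$\|Z_{t+1}-\Psi_t(Z_t)\|\le\Delta$ one can assign a word, such that
$a_0,\dots,a_t$ and $\Psi_0,\dots,\Psi_{t-1}$ determine $Z_t$ within
$3T\Delta$.
\end{lemma}

\noindent{\sl Proof.} For $A\ge2\Delta$ the set
$|X_l|,|P_l|\le Ae^{-\eta|l|}$ has a $\Delta$-net of at most
$e^{C\ln^2(A/\Delta)}$ points. It is obtained by rounding $O(\ln(A/\Delta))$
coordinates and dropping the rest. Let $a_0=\hat Z_0$ be a nearest point to
$Z_0$ in such a net of $\cK$. There are at most $e^{C\sqrt T}$ choices.

Let $\Psi^0$ be the time-one map of the linear lattice, which is an isometry.
Suppose that $\hat Z_t\in\cK$ satisfies $\|Z_t-\hat Z_t\|\le(2t+1)\Delta$.
Solutions starting in $\cK$ stay in $C\cK$ for a unit of time, so Duhamel's
formula gives
\[
\Psi_t(Z_t)-\Psi_t(\hat Z_t)=\Psi^0(Z_t-\hat Z_t)+r,\qquad
|r_l|\le CT\Delta\,e^{-\eta|l|}.
\]
Let $a_{t+1}$ approximate $r$ within $\Delta$, in a fixed net of at most
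$e^{C\ln^2T}$ points. Let $\hat Z_{t+1}$ be the point of $\cK$ nearest to
$\Psi_t(\hat Z_t)+a_{t+1}$. Projection onto the closed convex set $\cK$ does not
increase distances. Hence the error grows by at most $2\Delta$. \done

We will apply the lemma to solutions for one potential, with the maps $\Psi_t$
of another. By Gronwall's inequality one may take for $\Delta$ a constant times
the time integral of the difference of the forces along the solution. Two
solutions with the same maps and the same word are then within $CT\Delta$ of
each other on all of $[0,T]$.

\medskip\noindent{\sl Proof of Proposition 1.} Reflection of the lattice
exchanges the two types in (\ref{obs}), so we may assume $\partial_2y=\pm1$. By
(i) only sites $|l|<L_0$ can have $y_l\ge h_0$, for some fixed $L_0$. By
(\ref{reg}) and the boundedness of the third derivative of $y_l$, there are at
most $C$ peaks in a unit of time.

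\medskip\noindent{\sl 1. Choice of a block.} Call a height $h$
{\sl $j$-isolated} if no peak during $[-1,T+1]$ has a height $h'$ with
\[
\rho_j^2<|h'-h|\le\rho_j^{1/2}.
\]
These ranges are disjoint for different $j$. At least half of the heights in
(iii) have at most $m$ peak heights within distance $T^{-3}/2$, where $m$ is a
constant. Each of them is $j$-isolated for some $j\le m+1$. Hence $E_T$ is
covered by the events $E_{T,j}$, $j\le m+1$, in which at least $cT$ of the
heights in (iii) are $j$-isolated.

Fix $j$ and fix all blocks except $W_{y,j,T}$. Call its coefficient vector $\xi$
{\sl bad} if $E_{T,j}$ occurs, and choose one corresponding NLE for each bad
$\xi$. Apply Lemma 2 with the whole block deleted and $\Delta=T\epsilon$. This
divides the bad vectors into at most $e^{CT\ln^2T}$ classes. Within a class the
functions $y_l(t)$ agree on $[0,T]$ up to $CT^2\epsilon\ll\rho^2$.

\medskip\noindent{\sl 2. Choice of the bumps.} Fix a class and one of its NLEs,
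with observables $y_l^*$. To each of its $cT$ isolated heights we assign the
nearest bump $i$. We denote that height by $h_i$, so that
$|h_i-i\rho|\le\rho/2$. Let $\tau_i$ be the first time in $[-1,T+1]$ of a peak
with height within $\rho^2$ of $h_i$. By discarding bumps we obtain a set $I$,
still with $|I|\ge cT$, whose times $\tau_i$ lie in $[2,T-2]$ and are at least
$3$ apart. Put $t_i=\lfloor\tau_i\rfloor-1$.

An NLE of the class can feel the bump $i$ in the bond $(l-1,l)$ only when
$|y_l^*(t)-i\rho|\le3\rho$. Suppose that also $|\dot y_l^*(t)|\le\eta$. Following
$y_l^*$ uphill and using (\ref{reg}), we reach a peak within the time
$|\dot y_l^*(t)|/\eta$. Its height exceeds $y_l^*(t)$ by an amount comparable to
$\dot y_l^*(t)^2$. Isolation therefore leaves two cases.

\smallskip
a) {\sl Grazing.} The time $t$ is within $C\rho^{1/2}$ of a peak whose height is
within $\rho^2$ of $h_i$, and $y_l^*(t)\le h_i+\rho^2$. Then
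$\chi'(y_l/\rho-i)\ge0$ for every NLE of the class. For the peak at $\tau_i$ this
factor equals $1$ on a time interval of length $c\rho^{1/2}$.

b) {\sl Crossing.} We have $|\dot y_l^*(t)|\ge c\rho^{1/4}$. Above $h_0$ there
are at most $CT$ intervals of monotonicity. So the crossings of one bump last at
most $CT\rho^{3/4}$ in total.

\medskip\noindent{\sl 3. Description of the trajectories.} Fix also the
coefficients $\xi_i$ with $i\notin I$, and put $\kappa=\epsilon\rho^{1/2}$. To
each remaining bad vector of the class we attach three data.
\begin{itemize}
\item The word of Lemma 2 for the potential with all bumps of $I$ deleted. By a)
and b) we can take $\Delta=CT\kappa$.
\item The word of Lemma 2 when $\Psi_t$ contains the bumps $i\in I$ with
$t_i\le t$, with their true coefficients, and omits the other bumps of $I$. The
omitted bumps are not grazed during $[t,t+1]$. So we can take
$\Delta=CT^2\kappa\rho^{1/4}$.
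\item A nearest point to the final state $Z_T$ in a fixed
$\kappa\rho^{1/4}$-net of $\cK$.
\end{itemize}
There are at most $e^{CT\ln^2T}$ possible data. We claim that they determine
$\xi$.

\medskip\noindent{\sl 4. Proof of the claim.} Suppose that $\xi\ne\xi'$, with
NLEs $X$ and $X'$, have the same data. Let $i$ be the bump with the earliest
$\tau_i$ at which they differ. We consider $w=\pm(X-X')/\kappa$ on $[t_i,T]$ and
take $t_i$ as the origin of time in Lemma 1.

The first datum gives $\|(w,\dot w)\|\le CT^2$. In the second datum the maps
$\Psi_t$ of $\xi$ and $\xi'$ coincide for $t<t_i$. Together with the third datum
this gives $\|(w,\dot w)\|\le CT^3\rho^{1/4}\le\delta$ at both ends. Thus (a)
holds.

The function $w$ solves (\ref{lin}). Here $\cL$ is the Hessian of the potential
energy with coefficients $\xi$, averaged over the segment from $X'$ to $X$, and
it satisfies (\ref{coef}). With $y'_l=y(X'_{l-1},X'_l)$ the force is
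\[
F_l=\mp\rho^{-1/2}\sum_{i'\in I}(\xi_{i'}-\xi'_{i'})
\Big(\chi'(y'_l/\rho-i')\,\partial_2y
+\chi'(y'_{l+1}/\rho-i')\,\partial_1y(X'_l,X'_{l+1})\Big).
\]
By a) and b) we have $\int\|F\|\,dt\le CT$. Let $F^0$ consist of the
$\partial_2y$ terms of the bump $i$ at its grazing times. By a) they all have
the same sign, which we make positive by the choice of sign in $w$. Since
$|\xi_i-\xi'_i|\ge1/Q$ and $\tau_i-t_i<2$,
\[
[F^0]\ge cQ^{-1}\lambda(s)^{-L_0}e^{-s(\tau_i-t_i)}\ge e^{-3s}.
\]

The rest $F^1$ has three parts. The $\partial_1y$ terms of the same grazings act
one site further to the left, and contribute at most $C[F^0]/\lambda(s)$ to
$[F^1]$. The grazings of later bumps occur after $\tau_i+2$, and contribute at
most $CT\lambda(s)^{L_0}e^{-s(\tau_i-t_i+2)}$. All crossings together contribute
at most $CT^2\lambda(s)^{L_0}\rho^{1/4}$. Now $\lambda(s)\sim s^2/\phi_2$ and
$\ln Q\ll s\ll\ln(1/\rho)$, so $[F^1]\le[F^0]/s$. Thus (b) and (c) hold as well.
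This contradicts Lemma 1 and proves the claim.

\medskip
Of the $Q^{|I|}$ choices of $(\xi_i)_{i\in I}$, at most $e^{CT\ln^2T}$ therefore
give a bad vector of the class. We average over the other coefficients and sum
over the classes. The probability of $E_{T,j}$ is at most
$\exp(CT\ln^2T-cT\ln^3T)$. This is summable in $T$. There are countably many
triples $y,h_0,\eta$, so the Borel-Cantelli lemma completes the proof. \done

\section{Many-frequency localized excitations}

Let us fix an admissible $U$ for which the conclusion of Proposition 1 holds,
and a quasiperiodic NLE (\ref{qp}). Put $\partial_\omega=\omega\cdot\nabla$. We
need the following property of functions on a torus, which is proved in the
Appendix.

\begin{lemma}
Let $Y\in C^n(\T^n)$, and suppose that $\partial_\omega^2Y<0$ on
$\Sigma=\{Y>h_0,\ \partial_\omega Y=0\}$. If $Y$ is not locally constant on
$\Sigma$, then there is $\eta>0$ with the following property. For infinitely
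many integers $T$ there is a $\theta$ such that $Y(\theta+\omega t)$ has at
least $\eta T$ peaks in $[0,T]$, with heights at least $h_0+\eta$ which differ
pairwise by more than $T^{-3}$.
\end{lemma}

We apply it to $Y=y(K_{l-1},K_l)$. All orbits on the torus satisfy (i) with a
common constant, and also (ii) if $h_0$ is regular. Proposition 1 then implies:
\begin{quote}
$(*)$ For every observable of the family, the height of the peaks above a
regular rational level is a locally constant function of their position on the
torus.
\end{quote}

\noindent{\sl Proof of Theorem 2.} All displacements are at most $M$, and
$\partial_1\partial_2U<0$. Hence
\begin{equation}
\ddot X_l\le-\partial_2U(M,X_l)-\partial_1U(X_l,M). \label{top}
\end{equation}
At $X_l=M$ the right side equals $-V'(M)<0$. So every level slightly below $M$
is regular for $y=v$. Only finitely many sites reach such a level. By $(*)$ and
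compactness there are only finitely many turning values near $M$. Hence there is
$h\in(0,M)$ such that $\ddot X_l<0$ whenever $X_l\ge h$, and all turning values
above $h$ equal $M$.

For a site which attains $M$, the set $\{K_l=M\}$ thus coincides with
$\{K_l>h,\ \partial_\omega K_l=0\}$. It is a compact hypersurface transverse to
$\omega$. The linear flow on the torus is minimal, so every orbit crosses it
with bounded gaps. For a negative minimum we use $y=-v$. \done

\noindent{\sl Proof of Theorem 1.} Suppose that $M>0$. Otherwise the solution is
zero, or the same argument applies to its minimum. The preceding proof did not
use the form (\ref{kg}), so its conclusions hold here. Let the site $0$ attain
$M$, and let $\Sigma_0$ be a connected component of $\{K_0=M\}$. On the orbit
starting at $\theta\in\Sigma_0$ the displacement $X_0$ first descends strictly
from $M$ to $h$. For $h<a<M$ let $G_\pm(a,\theta)$ be the value of $X_{\pm1}$ at
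the moment of this descent when $X_0=a$. Let us show that $G_\pm$ does not
depend on $\theta$.

Take $a$ rational and use the first observable in (\ref{obs}). Choose an integer
$A$ with $J\subset[-A,A]$, and put $h_0=pa^2-A-1$, which is positive for large
$p$. The inequality $y_l\ge h_0$ forces $p(X_{l-1}-a)^2\le2A+1$. There are no
turning points near $a$. So for large $p$ we have in this range
$|P_{l-1}|\ge c$, with $c$ independent of $p$, and
\[
\ddot y_l=\ddot X_l-2pP_{l-1}^2-2p(X_{l-1}-a)\ddot X_{l-1}
\le C-2c^2p+C\sqrt p<0 .
\]
Thus $h_0$ is regular. During the descent $y_1$ has exactly one peak, and its
position depends continuously on $\theta$. By $(*)$ its height is constant on
$\Sigma_0$. This height minus $pa^2$ tends to $G_+(a,\theta)$ as $p\to\infty$.
Hence $G_+$ is independent of $\theta$ for rational $a$, and by continuity for
all $a$. The second observable in (\ref{obs}) gives the same result for $G_-$.

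During the descent the particle $0$ therefore obeys the closed equation
\[
\ddot X_0=-\partial_2U(G_-(X_0),X_0)-\partial_1U(X_0,G_+(X_0)),
\]
and it starts from rest at $M$. The energy integral of this equation determines
$P_0$ as a function of $X_0$, and a quadrature determines $X_0(t)$. So $X_0(t)$
and $X_1(t)$ are the same for all $\theta\in\Sigma_0$ on an interval of time.

Since $\partial_1\partial_2U<0$, equation (\ref{eom}) can be solved uniquely for
$X_{l+1}$ or for $X_{l-1}$. By induction the motion of all particles is the same
on that interval. By uniqueness for the initial value problem it is the same at
all times. The orbit of a point $\theta\in\Sigma_0$ returns to $\Sigma_0$ at
some time $t_*>0$. Hence $K_l(\theta'+\omega t_*)=K_l(\theta')$ for all
$\theta'$ on this orbit, and by density on the whole torus. The NLE has period
$t_*$. \done

\section{Conclusion}

For almost every admissible nearest neighbour chain, exponentially localized
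motion on a $C^n$ torus of dimension $n$ is periodic. This establishes the
many-frequency statement of \cite{flach} as a generic property, without
linearization of the tails and without any small parameter. A single potential
with localized tori, such as the one announced in \cite{ql}, is compatible with
this result. If it is admissible, all its exponentially localized smooth tori
with nonperiodic linear flow are removed by an arbitrarily small smooth change
of $U$ which leaves the phonon band unchanged.

Proposition 1 does not assume quasiperiodicity, and neither does (\ref{top}).
Consider, for almost every $V$, any NLE with $M=\sup X_l(t)>0$. During $[0,T]$
it can have only $o(T)$ turning values near $M$ which are pairwise more than
$T^{-3}$ apart. This also excludes chaotic NLEs which produce new amplitudes
near $M$ at a positive rate.

Let us note what has not been shown. The complete statement of Theorem 1 uses
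perturbations of a general potential $U(u,v)$. Within the smaller class
(\ref{kg}), Theorem 2 leaves open quasiperiodic motions with an exactly constant
maximal amplitude. The perturbations are smooth but not analytic, and no
particular model such as the $\phi^4$ chain is decided. Exponential localization
is needed for the continuation in Section 3, so more slowly decaying solutions
are not excluded. Acoustic chains ($v_2=0$) and lattices of higher dimension are
not treated.

\appendix
\section{}

Let us prove Lemma 3. The set $\Sigma$ is a $C^{n-1}$ hypersurface transverse to
$\omega$. Near a point of $\Sigma$ let $f(\theta)$ be the value of $Y$ at the
nearby intersection of the line $\theta+\R\omega$ with $\Sigma$. Since
$\partial_\omega Y=0$ there, $\nabla f(\theta)$ equals $\nabla Y$ at the
intersection. So $f$ is $C^n$. Put $G=\nabla Y|_\Sigma$. The kernel $N(\theta)$
of the Hessian $f''(\theta)$ contains $\omega$, and it is the orthogonal
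complement of the image of $dG$. Let $k$ be the maximal rank of $dG$ on
$\Sigma$.

\medskip\noindent{\sl 1. Compact fibres.} We use the following form of Sard's
theorem \cite[Theorem 3.4.3]{fed}. For a $C^r$ map on an $m$-dimensional
manifold, the image of the points of rank at most $\nu<m$ has zero Hausdorff
measure of dimension $\nu+(m-\nu)/r$. If $k\ge1$ we take $m=r=n-1$ and
$\nu=k-1$. The image of $G$ contains a $k$-dimensional manifold. So $G$ has a
value $g$ all of whose preimages have rank $k$. If $k=0$, every value has this
property.

Let $\mathcal F$ be a connected component of $G^{-1}(g)$. By the constant rank
theorem it is a manifold, $N$ is constant along it, and its tangent space
together with $\omega$ spans $N$. Suppose that $g\cdot e>0$ for some $e\in N$.
Move within $\mathcal F$ with velocity $e$ modulo $\omega$. Since
$g\cdot\omega=0$, the function $Y$ increases at the constant rate $g\cdot e$.
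The motion stays in a compact set $\mathcal F\cap\{Y\ge{\rm const}\}$ and so
continues forever. This is impossible because $Y$ is bounded.

Hence $g\perp N$, the function $Y$ is constant on $\mathcal F$, and $\mathcal F$
is compact. If $k=0$ this gives $G\equiv0$, contrary to the hypothesis. So
$k\ge1$.

Take a compact neighbourhood of $\mathcal F$ in $\Sigma$ on which the rank is
$k$ and whose boundary does not meet $G^{-1}(g)$. Its boundary does not meet the
nearby fibres of $G$ either. So all points of $\Sigma$ close to $\mathcal F$ lie
on compact components of fibres, of rank $k$.

\medskip\noindent{\sl 2. The kernel is locally constant.} For such a component
let $N_0$ be the real span of $N\cap\Z^n$. Displacements along paths in the
component lie in $N$, and those along closed paths lie in $N_0$. They define a
submersion of the component into $N/(N_0+\R\omega)$. Its image is open and
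compact, so $N=N_0+\R\omega$. Only countably many subspaces have this form.
Since $N(\theta)$ is continuous, it is constant near a point
$\theta_0\in\mathcal F$.

A proper rational subspace cannot contain $\omega$, so $\dim N_0=n-k-1\le n-2$.
Choose independent integer vectors $e_1,e_2\perp N_0$. The number
$\zeta=(e_2\cdot\omega)/(e_1\cdot\omega)$ is irrational, and
$e_2-\zeta e_1\perp N$.

\medskip\noindent{\sl 3. Returns.} Let $\mathcal S$ be a small disc centred at
$\theta_0$ in the hyperplane $\theta_0+\omega^\perp$. By minimality every orbit
crosses $\mathcal S$ at least $cT$ times during $[1,T-1]$. A crossing at $x$
gives a peak in $[0,T]$ of height $f(x)\ge h_0+c$.

Two crossings $x,x'$ at times $t<t'$ satisfy $x'=x+\omega(t'-t)-m$ with
$0\ne m\in\Z^n$. Thus $x'=x-\pi m$, where $\pi$ is the orthogonal projection
onto $\omega^\perp$. The vector $m$ lies within ${\rm diam}\,\mathcal S$ of the
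segment $[0,T]\omega$, so there are at most $CT$ possibilities. For small
$\mathcal S$ they all satisfy $0<|e_1\cdot m|\le C_1T$.

Let $q$ be a denominator of a continued fraction convergent of $\zeta$. Then
$|m_2-\zeta m_1|\ge1/(2q)$ for all integers with $0<|m_1|<q$ \cite{khin}. We
choose $T=\lfloor q/(2C_1)\rfloor$, which gives infinitely many values of $T$.
Since $e_2-\zeta e_1\perp N$, the component $m^\perp$ of $m$ orthogonal to $N$
satisfies $|m^\perp|\ge c/T$.

\medskip\noindent{\sl 4. Separation of the heights.} On the convex set
$\mathcal S\cap(\mathcal S+\pi m)$ the function $f(x)-f(x-\pi m)$ has the
gradient
\[
\int_0^1f''(x-\tau\pi m)\,m^\perp\,d\tau .
\]
The matrix $f''(\theta_0)$ is invertible on $N^\perp$. So for small $\mathcal S$
the derivative of this function in the fixed direction $f''(\theta_0)m^\perp$ is
at least $c/T$. Its absolute value is therefore at most $T^{-3}$ only on a set
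of measure at most $CT^{-2}$.

The union of these sets over all $m$ has measure at most $C/T$. Averaged over
$\theta\in\T^n$, an orbit crosses this union at most $C$ times during $[0,T]$.
We choose an orbit which does not exceed the average and discard those
crossings. At least $cT-C$ peaks remain, and their heights differ pairwise by
more than $T^{-3}$. \done

\begin{thebibliography}{99}
\bibitem{ma} R. S. MacKay and S. Aubry, Nonlinearity {\bf 7}, 1623 (1994).
\bibitem{aubry} S. Aubry, Physica D {\bf 103}, 201 (1997).
\bibitem{fg} S. Flach and A. V. Gorbach, Phys. Rep. {\bf 467}, 1 (2008).
\bibitem{flach} S. Flach, {\sl Conditions on the existence of localized
excitations in nonlinear discrete systems}, Phys. Rev. E {\bf 50}, 3134 (1994).
\bibitem{yuan} X. Yuan, Commun. Math. Phys. {\bf 226}, 61 (2002).
\bibitem{fsw} J. Fr\"ohlich, T. Spencer and C. E. Wayne, J. Stat. Phys.
{\bf 42}, 247 (1986).
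\bibitem{ja} M. Johansson and S. Aubry, Nonlinearity {\bf 10}, 1151 (1997).
\bibitem{bv} D. Bambusi and D. Vella, Discrete Contin. Dyn. Syst. B {\bf 2},
389 (2002).
\bibitem{ql} Y. Qin and Y. Li, {\sl Nested critical point theory},
arXiv:2612.45111, Section 1.5.
\bibitem{sigal} I. M. Sigal, Commun. Math. Phys. {\bf 153}, 297 (1993).
\bibitem{sw} A. Soffer and M. I. Weinstein, Invent. Math. {\bf 136}, 9 (1999).
\bibitem{bambusi} D. Bambusi, Commun. Math. Phys. {\bf 324}, 515 (2013).
\bibitem{kk} A. I. Komech and A. A. Komech, Arch. Ration. Mech. Anal.
{\bf 185}, 105 (2007).
\bibitem{as} S. Aubry and R. Schilling, {\sl Anomalous thermostat and intraband
discrete breathers}, arXiv:0908.0169.
\bibitem{yuan2} X. Yuan, {\sl KAM theorems and open problems for infinite
dimensional Hamiltonian with short range}, arXiv:1212.4559.
\bibitem{kh} V. Yu. Kaloshin and B. R. Hunt, Ann. of Math. {\bf 165}, 89 (2007).
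\bibitem{chr} J. P. R. Christensen, Israel J. Math. {\bf 13}, 255 (1972).
\bibitem{hsy} B. R. Hunt, T. Sauer and J. A. Yorke, Bull. Amer. Math. Soc.
{\bf 27}, 217 (1992).
\bibitem{fed} H. Federer, {\sl Geometric Measure Theory} (Springer, 1969).
\bibitem{khin} A. Ya. Khinchin, {\sl Continued Fractions} (University of Chicago
Press, 1964).
\end{thebibliography}
\end{document}
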